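\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\HH{\mathbb H}
\def\eps{\varepsilon}\def\id{\mathrm{id}}

\begin{document}

\title{The widths of the Arnold tongues determine a family of critical circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the devil's staircases of two analytic families of critical circle maps differ, near one irrational height, by a $C^1$ change of parameter, then the two families are analytically conjugate there. It is enough that the ratios of the widths of their tongues have one-sided limits at a sequence of rationals. The proof rests on an inverse theorem: under a nondegeneracy condition, an analytic circle homeomorphism $f$ with a critical point is determined, up to conjugacy by a rotation, by the rotation numbers of the maps $f+a$.
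\end{abstract}

\maketitle

\section{Introduction}

We ask how much of a family of circle maps can be recovered from the positions of its tongues.

We work with lifts. An \emph{analytic circle homeomorphism} is an increasing real analytic homeomorphism $f$ of $\R$ with $f(x+1)=f(x)+1$. Its rotation number is $\rho(f)$. It is a \emph{critical circle map} if its real critical points are the integers and they are cubic.

\begin{defn}
A family is a real analytic map $(t,x)\mapsto f_t(x)$ such that each $f_t$ is an analytic circle homeomorphism and $\partial_tf_t>0$. It is critical if each $f_t$ is a critical circle map. Its staircase is the function $\rho_f(t)=\rho(f_t)$. For $r$ rational, the tongue of $r$ is the interval $\rho_f^{-1}(r)$, and $w_f(r)$ is its length.
\end{defn}

The two classical critical families are the Arnold family and the Blaschke family (the latter written in the variable $z=e^{2\pi ix}$):
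\begin{equation}\label{examples}
x\mapsto x+t-\frac1{2\pi}\sin 2\pi x,\qquad\qquad z\mapsto e^{2\pi it}z^2\,\frac{z-3}{1-3z}.
\end{equation}

For the double standard maps, which have degree two, Dezotti \cite{De} showed that each tongue is connected and has a single superattracting parameter, situated on the critical line. His question about the shape of the tips was answered in \cite{BBCE}. He also suggested comparing the family with a family of Blaschke products. We show in section \ref{two} that his superattracting parameters determine the map. This is easy, because in degree two the multiplier of a repelling fixed point appears as a scaling exponent in parameter space.

In degree one there is no repelling cycle on the circle at the bifurcation parameters, and the known results describe what all families have in common. The tongues have full measure \cite{Sw}, and the dimension of their complement is observed to be universal \cite{JBB}. Renormalization is hyperbolic \cite{Ya2}, which accounts for the universal scaling rates. Two critical circle maps with the same irrational rotation number are $C^1$ conjugate \cite{KT}. See \cite{dFG} for a survey.

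It is then natural to ask whether two critical families are also $C^1$ equivalent in the parameter. For infinitely renormalizable unimodal maps of bounded type the corresponding holonomy is indeed smooth \cite{dFdMP}. Our main result is that for staircases this happens only for the trivial reason.

\begin{thm}\label{main}
Let $(f_t)$ and $(g_s)$ be critical families with $\rho_f(0)=\rho_g(0)=\alpha$ irrational. The following are equivalent.
\begin{enumerate}
\item There are rationals $r_k\to\alpha$ such that, for each $k$, the ratio $w_g(r)/w_f(r)$ has a limit as the rational $r$ tends to $r_k$ from above.
\item There is a germ of $C^1$ diffeomorphism $\eta$ of $(\R,0)$ with $\rho_g\circ\eta=\rho_f$.
\item There are a germ of analytic diffeomorphism $\eta$ of $(\R,0)$ and circle diffeomorphisms $H_t(x)$, analytic in $(t,x)$, such that $H_t\circ f_t=g_{\eta(t)}\circ H_t$ for all small $t$.
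\end{enumerate}
\end{thm}

Thus an arbitrarily small nonconstant piece of the staircase is a complete invariant of local analytic conjugacy. No arithmetic condition is put on $\alpha$.

\begin{cor}\label{AB}
The staircases of the two families \eqref{examples} are not $C^1$ equivalent near any irrational height.
\end{cor}

The proof uses an inverse theorem for translation families, which also covers some diffeomorphisms. We say that $f$ has a \emph{simple minimum} if $f-\id$ attains its minimum at only one point modulo $1$, and $f''\ne0$ there.

\begin{thm}\label{inverse}
Let $f$ and $g$ be analytic circle homeomorphisms, each with a simple minimum. Assume that $f$ has a real critical point, or that $f-\id$ and $g-\id$ are trigonometric polynomials. If $\rho(f+a)=\rho(g+a)$ for all $a$, then $g(x)=f(x-\theta)+\theta$ for some $\theta\in\R$.
\end{thm}

Several ideas below come from earlier work. The $n^{-3}$ law for the tongues accumulating on a given tongue is in \cite{Jo,GS}. The role of the transition map of a saddle-node goes back to \cite{NPT}, and its use for rotation numbers of diffeomorphisms to \cite{AY,Go}. Avila \cite{Av} used parabolic maps to show that the conjugacy of \cite{KT} need not have a H\"older derivative. Passage times are computed by residues of vector fields in the theory of parabolic implosion, see \cite{BT}. Regularity of a correspondence between parameter spaces is known to impose strong restrictions for chaotic unimodal maps \cite{AM} and for straightening maps \cite{IM}, and the extension of local conjugacies by the dynamics is the theme of \cite{BE}. To our knowledge, theorems \ref{main} and \ref{inverse} are new.

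Section \ref{general} collects properties of critical families. Section \ref{edge} expands the staircase to all orders at the end of a tongue, and section \ref{translation} deduces theorem \ref{inverse}. In section \ref{conjugacy} we apply that theorem to transition maps and obtain analytic conjugacies at parabolic parameters, on a domain of fixed size. Section \ref{families} assembles them into a conjugacy of families.

\section{The case of degree two}\label{two}

Let $f$ be an increasing real analytic map with $f(x+1)=f(x)+2$, and put $f_a=f+a$. The semiconjugacy $\phi_a=\lim2^{-n}f_a^n$ to the doubling map is continuous and nondecreasing in $a$ and $x$. Put $\kappa_f(a)=\phi_a(0)$, so that $\kappa_f(a+1)=\kappa_f(a)+1$.

For $f(x)=2x-\frac1\pi\sin2\pi x$, the superattracting parameter $a_\tau$ of type $\tau$ found in \cite{De} satisfies $\kappa_f(a_\tau)=\tau$. The types are dense, so these parameters determine $\kappa_f$.

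\begin{prop}
If $f$ and $g$ are two such maps and $\kappa_f=\kappa_g$, then they are conjugate by a translation.
\end{prop}

\begin{proof}
Let $x(a)$ and $y(a)$ be the largest fixed points of $f_a$ and $g_a$ in $\R$. Then $x(a)=\max\phi_a^{-1}(0)$. Off a discrete set $E$ of parameters, $x$ and $y$ are analytic and repelling, with $x'=1/(1-f'(x))<0$ and $y'=1/(1-g'(y))$.

Let $a_*\notin E$ be the right endpoint of $\kappa_f^{-1}(i/2^j)$, where $i\in\Z$ and $j\geq1$. The difference $f_a^j(0)-i-x(a)$ vanishes at $a_*$ and has positive derivative. For $a=a_*+\eps$, the point $f_a^j(0)-i$ therefore leaves a fixed small neighbourhood of $x(a)$ after $\log(1/\eps)/\log\lambda+O(1)$ iterates, where $\lambda=f'(x(a_*))$. Hence
\[\kappa_f(a_*+\eps)-\kappa_f(a_*)\asymp\eps^{\log2/\log\lambda},\]
and so $f'(x(a_*))=g'(y(a_*))$.

The set of these $a_*$ has uncountable closure, so it accumulates outside $E$. Thus $f'(x)=g'(y)$ on an interval of parameters. There $y=x+\theta$ with $\theta$ constant, and $g(y)-y=-a=f(x)-x$.
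\end{proof}

From now on all circle maps have degree one.

\section{General properties of critical families}\label{general}

\subsection{Known results}
A staircase is continuous and nondecreasing, and takes each irrational value at most once. The tongue of $p/q$ is a point only if some $f_t^q$ is a translation, which a critical point excludes. We use the following theorems about an analytic circle homeomorphism $f$.

\smallskip\noindent(K1) If $\rho(f)$ is irrational, then $f$ is topologically conjugate to a rotation \cite{Yo}.

\smallskip\noindent(K2) The set of $a$ with $\rho(f+a)$ irrational has measure zero if $f$ has a real critical point \cite{Sw}, and positive measure otherwise \cite{He1}.

\smallskip\noindent(K3) If $h_\eps$ is an analytic circle diffeomorphism depending analytically on $\eps$, and $\beta$ is Diophantine, then the solution $b(\eps)$ of $\rho(h_\eps+b)=\beta$ is analytic \cite{Ar,He2,Ri}.

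\smallskip
Suppose that $f'(0)=0$ and that $\rho(f)$ is irrational, with convergents $p_n/q_n$. Let $I_n$ be the closed interval with endpoints $0$ and $f^{q_n}(0)-p_n$. Every orbit meets $I=I_n\cup I_{n+1}$ modulo $1$. The first return map to $I$ has two \emph{branches}: $f^{q_{n+1}}-p_{n+1}$ on $I_n$, and $f^{q_n}-p_n$ on $I_{n+1}$. For fixed $n$ this description persists when $f$ is perturbed.

\smallskip\noindent(K4) For $n$ large, both branches have negative Schwarzian derivative at their noncritical points \cite[Lemma 4.1]{EFG}.

\smallskip
For $X\subset\C$ write $X^+=X\cap\HH$, where $\HH$ is the upper half-plane. The last result is the complex bounds of Yampolsky \cite{Ya1} and de Faria and de Melo \cite[Theorem 3.1 and Proposition 3.3]{dFdM}. In \cite{dFdM} the inverse branches are constructed inside a neighbourhood of the circle which can be taken arbitrarily thin.

\smallskip\noindent(K5) Let $f$ be a critical circle map with irrational rotation number. Let $A$ be a strip around $\R$ such that $f$ is holomorphic near $\overline A$ and has only real critical points there. For $n$ large there is a disc $V\supset I$, centred on $\R$ and of diameter less than $1$, with the following property. For each branch $\xi=f^N-M$ there are holomorphic maps
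\[B_0=\id,\ B_1,\dots,B_N:V^+\to A^+,\qquad f\circ B_{j+1}=B_j,\]
which continue the real inverses $f^{-j}$ from the interior of the range of $\xi$, and $B_N(V^+)+M$ is relatively compact in $V$.

\smallskip
The maps $B_j$ are univalent. They extend continuously to $\overline{V^+}$: by induction, the cluster set at a boundary point is connected and lies in a finite fibre of $f$.

\subsection{Edges and horn maps}
An \emph{edge} is the right endpoint $t$ of the tongue of some $p/q$, written in lowest terms. There $F=f_t^q-p$ satisfies $F\ge\id$, so all its fixed points have multiplier $1$. The intervals between consecutive fixed points are the \emph{gaps}. The edge is \emph{simple} if $f_t$ has only one cycle and $F''\neq0$ on it.

Let $(x_0,x_1)$ be a gap at a simple edge. Let $\Phi^+$ be a real repelling Fatou coordinate of $F$ at $x_0$, and $\Phi^-$ a real attracting one at $x_1$. They are univalent on petals and unique up to additive constants \cite{Mi}. The equation $\Phi^\pm\circ F=\Phi^\pm+1$ extends them to homeomorphisms from the gap onto $\R$. The \emph{horn map} is
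\[h=\Phi^-\circ(\Phi^+)^{-1}.\]
It is an analytic circle homeomorphism. Its critical points modulo $1$ are the images under $\Phi^+$ of the critical points of $F$ in the gap. Up to composition with translations on both sides, it depends neither on the constants nor on the gap.

\begin{lem}\label{simple}
Let $\rho_f(0)$ be irrational and let $t$ be an edge close enough to $0$.
\begin{enumerate}
\item[(a)] If the family is critical, or if $f_t=f+t$ with $f'(0)=0$, then $F''>0$ at all fixed points of $F$.
\item[(b)] If the family is critical, then $t$ is simple, and $F$ has exactly one critical point in each gap. The horn map has a simple minimum. The largest length of a gap tends to $0$ with $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $n$ as in (K4) for $f_0$. The conclusion of (K4) persists for small $t$. This is clear away from the critical points of a branch. Near such a point, all terms of
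\[Sf_t^N=\sum_{j<N}(Sf_t\circ f_t^j)\,\big((f_t^j)'\big)^2\]
are bounded above, and the term of the first passage near a critical point of $f_t$ tends to $-\infty$.

It follows that $SF(x)<0$ whenever $F'(x)\ne0$ and $x$, $F(x)$ are interior to $I$. Every cycle meets the interior of $I$, since $0$ is not periodic. If $F''$ vanished at a fixed point, so would $F'''$, because $F\geq\id$. Then $SF$ would vanish there. This proves (a).

Each gap contains at most one of the points $f_t^j(0)+i$ with $0\le j<q$ and $i\in\Z$. By (K1) these points become dense as $t\to0$, so the gaps become short. In particular the gap containing $0$ and its neighbours lie in the interior of $I$.

Suppose there were $k\ge2$ cycles. The maps $f_t$ and $x\mapsto x+1$ shift the sequence of gaps by multiples of $k$. So the orbit of a neighbouring gap would avoid $\Z$. On that gap $F$ would be a diffeomorphism with $SF<0$ and with derivative $1$ at both ends. The minimum principle would give $F'>1$ inside, which is absurd. Hence the edge is simple. Each gap then covers the critical point exactly once in $q$ iterates.

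Now let $(x_0,x_1)$ be the gap containing $0$. For $x$ near $x_1$,
\[S\Phi^-(x)=SF^j(x)+S\Phi^-(F^jx)\,(F^j)'(x)^2 .\]
Since $\Phi^-$ is univalent on a sector, $S\Phi^-(F^jx)=O(j^2)$, whereas $(F^j)'(x)=O(j^{-2})$. Letting $j\to\infty$ gives $S\Phi^-<0$ near $x_1$. In the same way $S\Phi^+>0$ near $x_0$. Hence $Sh<0$ off the critical points.

So between two consecutive critical points, which are one period apart, every zero of $h''$ is a nondegenerate maximum of $h'$. There is thus only one such zero, and $h'>1$ there since $h'$ has mean $1$. Therefore $h-\id$ has exactly two critical points per period, both nondegenerate.
\end{proof}

\subsection{Inverse branches and transversality}
In this subsection $(f_t)$ is critical and $\rho_f(0)$ is irrational.

\begin{lem}\label{stable}
Let $A,n,V$ be as in (K5) for $f_0$. After enlarging $A$ slightly, the conclusion of (K5) holds for $f_t$, with the same $n$ and $V$, for all small real $t$.
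\end{lem}

\begin{proof}
Suppose $B_{j,t}:V^+\to\HH$ has been constructed and tends uniformly to $B_{j,0}$ as $t\to0$. Where $B_{j+1,0}$ stays away from $\Z$, lift $B_{j,t}$ by the nearby local inverse of $f_t$. Near an integer $i$ we have $f_t=f_t(i)+u_t^3$, with $u_t$ a local coordinate depending continuously on $t$. Where $B_{j+1,0}$ is near $i$, lift by the branch of the cube root on $\overline\HH$ that is used for $t=0$. This is possible because $f_t(i)$ is real.

For small $t$ the two lifts agree where both are defined, since both are close to $B_{j+1,0}$ and $f_t$ is locally injective there. The resulting map $B_{j+1,t}$ omits $\R$ and tends uniformly to $B_{j+1,0}$. It agrees with $f_t^{-j-1}$ near the midpoint of the range of the branch. It then does so on the whole interior of that range, where no critical value is met.
\end{proof}

\begin{lem}\label{repeller}
For every strip $A$ around $\R$ there are a map $\xi=f_0^N-M$, a nonreal repelling fixed point $z_*$ of $\xi$, and a backward $\xi$-orbit $0=z_0,z_1,z_2,\dots$ tending to $z_*$, with $\xi'(z_j)\ne0$ for $j\ge1$. All the intermediate iterates of $f_0$ lie in $A$.
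\end{lem}

\begin{proof}
Apply (K5) to a thinner strip, and let $B=B_N+M$ be the inverse of one branch $\xi$. By Brouwer's theorem $B$ has a fixed point $z_*\in\overline{V^+}\cap V$. It is not real, because $f_0$ has no cycle. By the Schwarz lemma it is attracting for $B$ and attracts all of $V^+$.

Put $z_j=B^j(0)$. These points are not all real, since real orbits of $\xi$ are unbounded. So $z_j\to z_*$. The backward orbit does not meet $\Z$ again, since $0$ is not periodic.
\end{proof}

\begin{lem}\label{cob}
There is no periodic analytic function $v:\R\to\C$ with $\partial_tf_t|_{t=0}=v\circ f_0-f_0'v$.
\end{lem}

\begin{proof}
We may take $v$ real. Then $(\id+tv)^{-1}\circ f_t\circ(\id+tv)=f_0+O(t^2)\le f_{Ct^2}$ for some $C>0$. Thus $\rho_f(t)\le\rho_f(Ct^2)$ for small $t>0$. Iterating gives $\rho_f(t)\le\rho_f(0)$, which is impossible since $\rho_f(0)$ is irrational.
\end{proof}

\section{The staircase near an edge}\label{edge}

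Let $t_*$ be a simple edge, of rotation number $p/q$, in a family which need not be critical. Put $F_\eps=f_{t_*+\eps}^q-p$. In this section we place the origin at a fixed point of $F_0$.

For $\eps=-e^2$ this point splits into two fixed points $x(\pm e)$, where $x$ is analytic and $x'(0)>0$. Let $L(e)=\log F_{-e^2}'(x(e))$, so that $L(0)=0$ and $L'(0)>0$. For $\eps>0$ define
\begin{equation}\label{sigma}
\sigma(\eps)=\pi i\left(\frac1{L(i\sqrt\eps)}-\frac1{L(-i\sqrt\eps)}\right)=\frac{c+c_1\eps+c_2\eps^2+\cdots}{\sqrt\eps},\qquad c>0.
\end{equation}
The series converges. The point to retain is that $\sigma$ contains only odd powers of $\sqrt\eps$.

Choose integers $p',q'$ with $p'q-pq'=1$ and $0\le q'<q$. For $\beta\in\R$ and $n$ a large integer, define $r_n(\beta)$ as the solution $r$ of
\[\frac{q'r-p'}{qr-p}=\beta-n .\]
These numbers decrease to $p/q$.

\begin{prop}\label{expansion}
For each $m\ge1$ there is a function $h_\eps(w)$, polynomial in $\eps$ and analytic in $w$, with the following properties. The map $h_0$ is a horn map of $f_{t_*}$, and $h_\eps$ is an analytic circle homeomorphism for small $\eps\ge0$. Given $\beta\in\R$, write
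\[\{b:\rho(h_\eps+b)=\beta\}=[b^-(\eps),b^+(\eps)],\qquad \rho_f^{-1}(r_n(\beta))=[t_*+\eps_n^-,t_*+\eps_n^+].\]
Then, as $n\to\infty$,
\begin{equation}\label{quant}
\sigma(\eps_n^\pm)+b^\pm(\eps_n^\pm)=n+O\big((\eps_n^\pm)^m\big).
\end{equation}
\end{prop}

\subsection{The passage time}

\begin{lem}\label{gate}
For each $m\geq1$ there are $\delta>0$ and real functions $\Phi^-_\eps(x)$, $\Phi^+_\eps(y)$, analytic near $\{0\}\times(-\delta,0)$ and $\{0\}\times(0,\delta)$ respectively, such that $\Phi_0^\pm$ are Fatou coordinates of $F_0$ at $0$ and
\begin{equation}\label{passage}
\Phi^+_\eps(y)=\Phi^-_\eps(x)+n-\sigma(\eps)+O(\eps^m)\qquad\text{whenever }\eps>0\text{ and }y=F_\eps^n(x).
\end{equation}
The estimate is uniform for $x$ and $y$ in compact subsets of $(-\delta,0)$ and $(0,\delta)$.
\end{lem}

\begin{proof}
Let $P(\eps,x)=F_\eps(x)-x$. For small $\eps\ge0$ and small real $x$ we have $P\asymp\eps+x^2$. The function
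\[Q=P(\eps,x+\theta P)/P=1+\theta\,\partial_xP+O(P)\]
is analytic. So for any analytic germ $u(\eps,x)$, the expression
\[\mathcal Au=\int_x^{F_\eps(x)}\frac uP=\int_0^1\frac{u(\eps,x+\theta P)}{Q}\,d\theta\]
is an analytic germ. Moreover $\mathcal A(vP^k)\equiv\mu_kvP^k$ modulo $P^{k+1}$, where $\mu_k=\int_0^1(1+\theta\partial_xP)^{k-1}d\theta$ is a unit. By induction on $k$ we find a real germ $u$ such that
\[\mathcal Au=1+E,\qquad E\text{ divisible by }P^{m+1}.\]
On $\{P=0\}$ we have $u=1/\mu_0=\partial_xP/\log(1+\partial_xP)$. Hence the residues of $u/P$ at the two fixed points are $1/L(\pm i\sqrt\eps)$.

Compare the integral of $u/P$ over $[x,y]$ with the mean of its integrals along two conjugate paths, one above and one below both poles. That mean has the form $\Theta^+_\eps(y)-\Theta^-_\eps(x)$, where $\Theta^\pm$ are real primitives of $u/P$ and are analytic at $\eps=0$. The residue theorem gives
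\begin{equation}\label{sum}
\Theta^+_\eps(y)-\Theta^-_\eps(x)+\sigma(\eps)=n+\sum_{j<n}E_j,\qquad E_j=E(\eps,F_\eps^j(x)).
\end{equation}

We expand the sum. In the variable $w=-2/(F_0''(0)x)$, the map $F_\eps$ is
\[w\mapsto w+1+O(|w|^{-1}+|\eps||w|^2).\]
So if $\delta$ and then $\gamma>0$ are small, we have $|w_j-w_0-j|\le j/2$ for complex $|\eps|\le\gamma^2/j^2$ and for $x$ near the given compact set. On this disc of parameters $E_j$ is holomorphic and $O(j^{-2m-2})$. (For $j=0$ replace $j$ by $1$ in these bounds.)

By Cauchy's estimates, the coefficient of $\eps^l$ in $E_j$ is $O(j^{2l-2m-2})$. Also $E_j$ differs from its Taylor polynomial of degree $m-1$ by $O(j^{-2}|\eps|^m)$ on the disc. The sum $S^-_\eps(x)$ of these polynomials over all $j\ge0$ therefore converges. For $\eps>0$ and $n_0=\lfloor\gamma/\sqrt\eps\rfloor$ we get
\[\sum_{j<n_0}E_j=S^-_\eps(x)+O(\eps^m).\]
Iterating backwards from $y$, the last $n_0$ terms of \eqref{sum} give in the same way $S^+_\eps(y)+O(\eps^m)$. The two groups of terms are disjoint, as their points lie on opposite sides of $0$. The remaining points are $O(\sqrt\eps)$. There are $O(\eps^{-1/2})$ of them, and each contributes $O(\eps^{m+1})$.

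This proves \eqref{passage} with $\Phi^-=\Theta^-+S^-$ and $\Phi^+=\Theta^+-S^+$. Finally, $\Theta_0^\pm$ is the sum of $w$, a multiple of $\log|x|$ and an analytic germ, and
\[\Phi_0^-=\lim(\Theta_0^-\circ F_0^j-j),\qquad\Phi_0^+=\lim(\Theta_0^+\circ F_0^{-j}+j).\]
These are the usual formulas for Fatou coordinates.
\end{proof}

Applying \eqref{passage} with $n$ and with $n+1$ shows that $\Phi^\pm_\eps\circ F_\eps=\Phi^\pm_\eps+1+O(\eps^m)$ on compact sets.

\subsection{Proof of proposition \ref{expansion}}
Let $G_\eps=f_{t_*+\eps}^{q'}-p'$. The map $G_0$ sends each fixed point of $F_0$ to the preceding one. Take a compact interval in $(0,\delta)$ containing three fundamental domains of $F_0$, and $k$ such that $F_0^k\circ G_0$ maps it into $(-\delta,0)$. The analytic function
\[\tilde h_\eps=\Phi_\eps^-\circ F_\eps^k\circ G_\eps\circ(\Phi_\eps^+)^{-1}-k\]
is increasing, and commutes with $w\mapsto w+1$ up to $O(\eps^m)$.

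Its Taylor polynomial $\hat h_\eps$ of degree $m-1$ in $\eps$ commutes exactly with this translation, and so extends to $\R$. We have $\hat h_\eps'\ge-O(\eps^m)$. Thus for $C$ large,
\[h_\eps=(1-C\eps^m)\hat h_\eps+C\eps^m\,\id\]
is a homeomorphism for small $\eps\geq0$. By construction $h_0$ is a horn map.

For $\eps>0$ we have $F_\eps>\id$. Choose a homeomorphism $\Psi$ of $\R$ with $\Psi\circ F_\eps=\Psi+1$ which equals $\Phi^+_\eps+O(\eps^m)$ on a fundamental domain in our interval. By \eqref{passage},
\[\Psi\circ G_\eps\circ\Psi^{-1}=h_\eps-\sigma(\eps)+O(\eps^m)\]
uniformly on $\R$. The left side has rotation number $\rho(G_\eps)/\rho(F_\eps)$. Hence, with $r=\rho_f(t_*+\eps)$,
\[\rho\big(h_\eps-\sigma(\eps)-C'\eps^m\big)\le\frac{q'r-p'}{qr-p}\le\rho\big(h_\eps-\sigma(\eps)+C'\eps^m\big).\]
The functions $b^\pm$ are Lipschitz in $\eps$. Applying these inequalities at $\eps_n^\pm$ and just outside $[\eps_n^-,\eps_n^+]$ gives \eqref{quant}.\qed

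\subsection{Widths}
Write $w_h(\beta)$ for the width of the tongue of $\beta$ in the family $h+b$.

\begin{cor}\label{widths}
Let $h$ be the horn map at $t_*$. For every rational $\beta$,
\[w_f(r_n(\beta))=2c^2n^{-3}\big(w_h(\beta)+O(1/n)\big).\]
\end{cor}

\begin{proof}
By \eqref{sigma} and \eqref{quant} with $m=1$, we have $\eps_n^\pm=c^2\big(n-b^\pm(0)+O(1/n)\big)^{-2}$.
\end{proof}

\section{Translation families}\label{translation}

We prove theorem \ref{inverse}. By (K2), $f$ has a real critical point if and only if $g$ has one. The tongue of $0$ has the same edge $a_*=-\min(f-\id)=-\min(g-\id)$ in both families, and it is simple for both. The fixed points $x(e)$, $y(e)$ and the logarithms of their multipliers satisfy
\begin{equation}\label{levels}
f(x(e))-x(e)=g(y(e))-y(e)=e^2-a_*,\qquad L(e)=\log f'(x(e)),\quad M(e)=\log g'(y(e)).
\end{equation}

\subsection{An identity between multipliers}

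\begin{lem}
For small $e\neq0$,
\begin{equation}\label{identity}
\frac1{L(e)}-\frac1{L(-e)}=\frac1{M(e)}-\frac1{M(-e)}.
\end{equation}
\end{lem}

\begin{proof}
Fix $m$ and apply proposition \ref{expansion} to both families. We first choose $\beta$ so that $b_f^+$ and $b_g^+$ agree with analytic germs for small $\eps\ge0$. If $f$ and $g$ are diffeomorphisms, so are their horn maps, and (K3) applies.

Otherwise both horn maps have critical points. Take a rational $\beta=i/j$ close to some fixed irrational. By lemma \ref{simple}(a), for either horn map, all zeros of $(h_0+b^+(0))^j-i-\id$ are nondegenerate minima. Each of them continues to a local minimum of $(h_\eps+b)^j-i-\id$. Its value is analytic in $(\eps,b)$ with positive $b$-derivative, so it vanishes on an analytic graph over $\eps$. The function $b^+$ is the maximum of these finitely many graphs. For small $\eps\ge0$ it coincides with one of them.

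The sequence $\eps_n^+$ is the same for the two families. By \eqref{quant}, the function $\sigma_f-\sigma_g+b_f^+-b_g^+$ is $O(\eps^m)$ along it. This function is a convergent Laurent series in $\sqrt\eps$, so it has no term of order less than $\eps^m$. Its odd part is $\sigma_f-\sigma_g$. As $m$ is arbitrary, $\sigma_f=\sigma_g$, which is \eqref{identity}.
\end{proof}

\subsection{Separating the terms}
We continue the four germs $L(\pm e)$, $M(\pm e)$ simultaneously to a point near which each has the form
\begin{equation}\label{log}
k\log u+\ell(u),\qquad k\in\Z,\quad\ell\text{ holomorphic at }0,
\end{equation}
in a local parameter $u$, with the four integers $k$ not all zero.

For trigonometric polynomials the four multipliers are nonconstant algebraic functions of $e$. It suffices to go to a zero of one of them on their common Riemann surface.

When $f$ and $g$ have real critical points we stay in the real domain. Put $\varphi=f-\id$ and $\psi=g-\id$, and consider the compact real analytic curve
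\[\Gamma=\{\varphi(x_1)=\varphi(x_2)=\psi(y_1)=\psi(y_2)\}\subset(\R/\Z)^4 .\]
The arc $e\mapsto(x(e),x(-e),y(e),y(-e))$ lies on a circle of the normalization of $\Gamma$. Follow this circle in the direction $e>0$, until the common value of $\varphi$ and $\psi$ first returns to its minimum.

The minima are simple, so each coordinate has then either moved by a full period or come back to its initial position from the side on which it left. If all four had come back, the path would be running backwards along its initial half-branch. This cannot happen on the normalization. So some coordinate sweeps a full period and meets a critical point. Stop at the first moment when one of the four multipliers vanishes. Before that moment their logarithms are real analytic, and near it they have the form \eqref{log}, with all $k\ge0$.

In both cases \eqref{identity} persists along the path. Since $\log u$ is transcendental over the field of meromorphic germs, the identity still holds when $\log u$ is replaced by an indeterminate $X$. The poles in $X$ must cancel. Two of the four functions which give the same pole are proportional, with ratio equal to the ratio of their integers $k$. This ratio is $\pm1$, because \eqref{identity} gives $L'(0)=M'(0)$.

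A pole cannot be shared by $L(e)$ and $L(-e)$ alone. Indeed we would have $L(-e)=-L(e)$, and the two terms would add up. The same holds for $M$. So one of $L(\pm e)$ is proportional to one of $M(\pm e)$. This means that
\[L(e)=M(e)\qquad\text{or}\qquad L(e)=-M(-e).\]
The second case requires integers $k$ of opposite signs, so it only has to be considered for trigonometric polynomials.

In the first case, differentiating \eqref{levels} gives $x'=y'$. So $y=x+\theta$ and $g(x+\theta)=f(x)+\theta$, as required.

In the second case put $\tilde y(e)=y(-e)$. Then $g'(\tilde y)=1/f'(x)$, and \eqref{levels} gives $\tilde y'=-f'(x)x'$. Hence $\tilde y=\theta-f(x)$ and $g(\theta-f(x))=\theta-x$. This makes the transcendental entire function $f$ injective, which is impossible. Theorem \ref{inverse} is proved.\qed

\section{Conjugacy at an edge}\label{conjugacy}

Assume condition (1) of theorem \ref{main}. Let $t_k$ and $s_k$ be the edges of the tongues of $r_k$ in the two families. They are nonzero and tend to $0$. Write $D_R=\{|z|<R\}$.

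\begin{prop}\label{uniform}
For $k$ large there is an analytic circle diffeomorphism $H_k$ fixing $0$ and conjugating $f_{t_k}$ to $g_{s_k}$. The maps $H_k$ extend to a fixed strip around $\R$, and converge uniformly there to an analytic circle diffeomorphism $H_\infty$.
\end{prop}

We take $k$ so large that lemmas \ref{simple} and \ref{stable} apply. We write $f,g,H$ for $f_{t_k},g_{s_k},H_k$, and $r_k=p/q$, $F_f=f^q-p$, $F_g=g^q-p$.

\subsection{The conjugacy on the gaps}

\begin{lem}\label{gaps}
There is a circle homeomorphism $H$ fixing $0$ and conjugating $f$ to $g$, which is an analytic diffeomorphism on each gap. At each periodic point it carries Fatou coordinates to Fatou coordinates.
\end{lem}

\begin{proof}
By condition (1) and corollary \ref{widths}, the ratio $w_{h_g}(\beta)/w_{h_f}(\beta)$ does not depend on the rational $\beta$. By (K2), for either horn map the widths for $0\le\beta<1$ add up to $1$. So the ratio is $1$. By (K2) again, the staircases of $h_f+b$ and $h_g+b$ differ by a translation of $b$. Lemma \ref{simple}(b) allows us to apply theorem \ref{inverse}. We conclude that the Fatou coordinates on the gaps containing $0$ can be chosen so that $h_f=h_g$.

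On the gap of $f$ containing $0$, put
\[H=(\Phi_g^+)^{-1}\circ\Phi_f^+=(\Phi_g^-)^{-1}\circ\Phi_f^- .\]
The critical set of the common horn map is $\Phi_f^+(0)+\Z=\Phi_g^+(0)+\Z$. After adding the same integer to $\Phi_g^+$ and $\Phi_g^-$, we get $H(0)=0$.

The map $H$ is an analytic diffeomorphism near both ends of the gap. The formula $H=F_g^j\circ H\circ F_f^{-j}$ extends this property to the part of the gap to the left of $F_f(0)$. The formula $H=F_g^{-j}\circ H\circ F_f^j$ extends it to the part to the right of $0$. These two parts cover the gap.

The group generated by $f$ and $x\mapsto x+1$ acts transitively on the gaps, with stabilizer generated by $F_f$. So $H$ extends to a conjugacy on $\R$. The first iterate taking a gap to one that meets $\Z$ is a diffeomorphism, and the cycle contains no critical point. This gives the remaining assertions.
\end{proof}

By (K1) there is a homeomorphism $H_\infty$ fixing $0$ and conjugating $f_0$ to $g_0$. The maps $H_k$ are increasing and match the critical orbits, so $H_k\to H_\infty$ uniformly on $\R$.

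Let $I_f\subset V_f$ and $I_g\subset V_g$ be given by lemma \ref{stable}. Choose $R,d>0$ such that
\[\overline{D_R}\subset V_g,\qquad H_\infty^{-1}[-R,R]\cup\overline{D_d}\subset V_f,\qquad H_\infty[-d,d]\subset(-R/4,R/4).\]
We also require that $[-d,d]$ and $H_\infty[-d,d]$ be interior to $I_f$ and $I_g$. For $k$ large, all of this holds with $H$ in place of $H_\infty$.

\subsection{Crossing the parabolic points}
Fix integers $j_0\ge1$ and $i$ with $f_0^{j_0}(0)-i\in(-d,d)$. Let $x_0<x_1<x_2$ be the consecutive periodic points of $f$ such that
\[v=f^{j_0}(0)-i\in(x_0,x_1),\]
and let $y_l=H(x_l)$. The gaps shrink as $k\to\infty$. So for $k$ large we have $q>j_0$ and $[x_0,x_2]\subset(-d,d)$, and $[x_1,x_2]$ contains no point of $f^j(\Z)$ for $1\le j\le j_0$. The same holds for $g$ and the points $y_l$, with $H(-d,d)$ in place of $(-d,d)$.

Let $\Phi_f$ and $\Phi_g$ be repelling Fatou coordinates at $x_0$ and $y_0$, normalized so that $\Phi_f=\Phi_g\circ H$ just to the right of $x_0$. From now on these symbols denote their continuations through the upper half-plane.

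\begin{lem}\label{fatou}
The map $\Phi_f$ extends to a univalent map on $V_f^+$. This map extends holomorphically across $[x_1,x_2]$, with nonzero derivative. The same holds for $\Phi_g$, $V_g^+$ and $[y_1,y_2]$.
\end{lem}

\begin{proof}
Near $x_0$ the map $F_f$ is a composition of branches of the return map. Composing their inverses gives univalent maps $B_0=\id,B_1,\dots,B_q$ on $V_f^+$, with $f\circ B_{j+1}=B_j$. The map $B=B_q+p$ sends $V_f^+$ into itself, its image is relatively compact in $V_f$, and $B=F_f^{-1}$ near $x_0$.

The iterates of $B$ converge to $x_0$ on the upper part of the repelling petal. By normality they do so on all of $V_f^+$. Hence every orbit enters the petal, and the formula $\Phi_f=\Phi_f\circ B^j+j$ gives the univalent extension.

Let $J_j$ be the set of $x\in V_f\cap\R$ for which $B_j(x)$ is real. These sets decrease with $j$, and we claim that they are intervals containing $x_0$. Suppose this is true of $J_j$. Then $B_j(J_j)$ has length less than $1$, so at most one point of $J_j$ lies over a critical value, and it is not $x_0$. On each component of $J_j$ minus that point, the condition that $B_{j+1}$ be real is open and closed. Since $J_{j+1}$ is closed in $J_j$ and contains $x_0$, it is an interval.

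The point $v$ is not interior to $J_{j_0}$. Otherwise $B_{j_0}$ would be holomorphic at $v$, by reflection. This is impossible, since $f^{j_0}\circ B_{j_0}=\id$ and $B_{j_0}(v)=-i$ would be a critical point. Hence $J_{j_0}$ does not meet $[x_1,x_2]$.

So for $x\in[x_1,x_2]$, the point $B_j(x)$ is not real if $j\ge j_0$, and not an integer if $1\le j\le j_0$. None of these points is critical. Thus $B$ extends across $[x_1,x_2]$ with nonzero derivative and with values in $V_f^+$. We conclude using $\Phi_f=\Phi_f\circ B+1$.
\end{proof}

\begin{lem}\label{analytic}
The map $H$ is an analytic diffeomorphism of $\R$.
\end{lem}

\begin{proof}
By the identity theorem, $\Phi_f=\Phi_g\circ H$ along the upper side of the gap $(x_0,x_1)$. By lemma \ref{fatou}, the germ $\tilde H=\Phi_g^{-1}\circ\Phi_f$ taking $x_1$ to $y_1$ is a local diffeomorphism. It equals $H$ to the left of $x_1$. We have to show that it also equals $H$ to the right.

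By the same lemma, $\tilde H$ continues to the right, as a real analytic function with positive derivative, until its argument reaches $x_2$ or its value reaches $y_2$. The relation $\tilde H\circ F_f=F_g\circ\tilde H$ persists, so these two events occur together. Thus $K=H^{-1}\circ\tilde H$ is an analytic diffeomorphism of $(x_1,x_2)$ commuting with $F_f$. It must fix the only critical point of $F_f$ in this gap.

On the other hand, $H$ and $\tilde H$ both preserve the repelling Fatou coordinates at $x_1$ and $y_1$. For $H$ this is lemma \ref{gaps}, and $\tilde H$ is a holomorphic conjugacy of germs. So $K$ is a translation in the repelling coordinate of the gap. As it has a fixed point, it is the identity. Hence $H$ is an analytic diffeomorphism near $x_1$, and by the dynamics near every periodic point.
\end{proof}

\subsection{The size of the domain}

\begin{lem}\label{size}
Let $\Omega\supset D_d^+$ and $\Omega'\supset D_R^+$ be upper half-discs or the upper half-plane, and let $\Phi$, $\Phi'$ be univalent on them. Let $H$ be an increasing analytic diffeomorphism of $\R$ with $H[-d,d]\subset[-R/4,R/4]$. Suppose that, for some neighbourhood $W$ of $H^{-1}[-R,R]$, we have $W^+\subset\Omega$, $H(W^+)\subset\Omega'$ and $\Phi=\Phi'\circ H$ on $W^+$. Then $H$ extends to a univalent map from $D_{\exp(-100)d}$ into $D_R$.
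\end{lem}

\begin{proof}
Let $U=\Phi^{-1}(\Phi'(D_R^+))$ and $K=\Phi'^{-1}\circ\Phi:U\to D_R^+$. For $r<d$, let $\gamma_r$ be the maximal open arc of $\{|z|=r\}\cap U$ starting at the point $r$. Let $\ell(r)$ be the length of $K(\gamma_r)$. By the Cauchy--Schwarz inequality,
\[\int_0^d\frac{\ell(r)^2}r\,dr\le\pi\,\mathrm{area}(D_R^+)=\frac{\pi^2R^2}2<\frac{100R^2}{16}.\]
So $\ell(r)<R/4$ for some $r>\exp(-100)d$. The curve $K(\gamma_r)$ then ends at a point $w$ with $|w|<R/2$.

Let $z$ be the corresponding end of $\gamma_r$, and suppose it is not real. If $w\in\HH$ then $z\in U$, contrary to maximality. If $w\in\R$ then $K^{-1}=H^{-1}$ just above $w$, so $z$ is real. Hence $\gamma_r$ is the whole semicircle.

Consequently $U$ contains every Jordan curve $\gamma\subset D_r^+$ close enough to $\partial D_r^+$. The Jordan curve $\Phi(\gamma)=\Phi'(K(\gamma))$ bounds both the $\Phi$-image of the inside of $\gamma$ and the $\Phi'$-image of the inside of $K(\gamma)$. So the inside of $\gamma$ lies in $U$. Thus $D_r^+\subset U$, and we extend $K$ by reflection.
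\end{proof}

We can now prove proposition \ref{uniform}. By lemma \ref{analytic} and the identity theorem, lemma \ref{size} applies to $\Phi_f$, $\Phi_g$ and $H_k$, with $R$ and $d$ independent of $k$. So the $H_k$ are univalent and uniformly bounded on a fixed disc $D$ around $0$. They converge there to a univalent extension of $H_\infty$.

Given $x\in\R$, let $j\ge0$ be minimal with $f_0^j(x)\in D+\Z$. Then $f_0^j$ and $g_0^j$ are local diffeomorphisms at $x$ and $H_\infty(x)$. The formula
\begin{equation}\label{spread}
H_k=g_{s_k}^{-j}\circ H_k\circ f_{t_k}^j
\end{equation}
gives extension and convergence on a fixed disc around $x$, with a locally univalent limit. Finitely many such discs cover the circle.\qed

\section{Conjugacy of the families}\label{families}

\subsection{Proof of theorem \ref{main}}
Clearly (3) implies (2). Assume (2), and let $r_0$ be any rational close to $\alpha$, with edge $t_*$. As $r$ decreases to $r_0$, its tongue converges to $t_*$, so $w_g(r)/w_f(r)\to\eta'(t_*)$. This gives (1).

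Assume (1). After conjugating the family $(g_s)$ by the map $H_\infty$ of proposition \ref{uniform}, we may suppose that $g_0=f_0$ and that $H_k\to\id$ on a strip. Apply lemma \ref{repeller} in a thinner strip, on which $H_k\circ f_{t_k}=g_{s_k}\circ H_k$ holds for all large $k$. We now allow $t$ and $s$ to be complex.

The point $z_*$ continues to a repelling fixed point of $\xi_t=f_t^N-M$. It has a linearizing coordinate $\zeta_t$, holomorphic in $t$ and defined on a fixed neighbourhood of $z_*$. Fix $j$ with $z_j$ close to $z_*$. Let $\chi_t$ be the local inverse of $\xi_t^j$ near $0$ such that $\chi_0(0)=z_j$. Since $z_j\neq z_*$, the function
\[\Lambda_t^f(z)=\zeta_t(\chi_t(z))/\zeta_t(\chi_t(0))\]
is a local coordinate at $0$ depending holomorphically on $t$. Define $\Lambda_s^g$ in the same way, and put
\[H_{t,s}=(\Lambda_s^g)^{-1}\circ\Lambda_t^f .\]
This map is holomorphic in $(t,s,z)$ near the origin, and $H_{0,0}=\id$.

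For $k$ large, $H_k$ is a conjugacy close to the identity. It therefore matches the two fixed points and the two inverse branches, and it matches the linearizing coordinates up to a constant factor. Since $H_k(0)=0$, we get $H_k=H_{t_k,s_k}$ near $0$.

Formula \eqref{spread}, with $H_{t,s}$ in the middle, spreads this germ around the circle. We obtain discs $\Delta_l$ covering $\R$, finite in number modulo $1$, and maps $H^l_{t,s}$ holomorphic near $\overline{\Delta_l}$. They depend holomorphically on $(t,s)$, with $H^l_{0,0}=\id$ and $H^l_{t_k,s_k}=H_k$. Consider the following functions of $(t,s)$, indexed by $l$, $l'$ and real $x$:
\begin{equation}\label{eqs}
\begin{aligned}
&H^l_{t,s}(x)-H^{l'}_{t,s}(x)&&\text{for }x\in\Delta_l\cap\Delta_{l'},\\
&H^{l'}_{t,s}(f_t(x))-g_s(H^l_{t,s}(x))&&\text{for }x\in\Delta_l,\ f_0(x)\in\Delta_{l'}.
\end{aligned}
\end{equation}
They are holomorphic on a common bidisc, and all vanish at $(t_k,s_k)$ for large $k$.

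Suppose all their $s$-derivatives vanished at the origin. The functions $\partial_sH^l_{t,s}|_{(0,0)}$ would then glue to a periodic function $v$ with $\partial_sg_s|_{s=0}=v\circ g_0-g_0'v$. This contradicts lemma \ref{cob}.

So the zero set of one of the functions \eqref{eqs} is locally a holomorphic graph $s=\eta(t)$, and $s_k=\eta(t_k)$ for large $k$. On this graph each of the functions vanishes at all these $t_k$, hence identically. The maps $H^l_{t,\eta(t)}$ therefore glue to a map $H_t$ with $H_t\circ f_t=g_{\eta(t)}\circ H_t$. Both $\eta$ and $H_t$ are real at $t=t_k$, hence for all small real $t$.

Finally $\eta'(0)\ne0$. Otherwise, differentiating the conjugacy at $t=0$ would contradict lemma \ref{cob} for $(f_t)$. This proves (3).\qed

\subsection{Proof of corollary \ref{AB}}
Suppose the staircases were $C^1$ equivalent near an irrational height. By theorem \ref{main}, an Arnold map $f$ and a Blaschke map $g$, both at simple edges, would be conjugate by an analytic circle diffeomorphism $H$. We may assume $H(0)=0$.

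For both maps, every real local inverse extends to a univalent map $\HH\to\HH$. Indeed, the critical values of $f$ are real. It has no finite asymptotic value, since the set of these is invariant under $z\mapsto z+1$ and is finite by the Denjoy--Carleman--Ahlfors theorem (compare \cite{De}). For the Blaschke product, the part of the preimage of the unit disc lying in that disc is a topological disc, mapped with degree two and ramified only at $0$. In the variable $x$ it becomes a subdomain of $\HH$ mapped conformally onto $\HH$.

As in lemma \ref{fatou}, the repelling Fatou coordinates extend univalently to $\HH$. Lemma \ref{size} then applies for every $d$, with $R=4(d+1)$. So $H$ is entire and of linear growth, which forces $H=\id$. But $f'$ is entire and $g'$ has poles.\qed

\section{Open questions}

We do not know whether theorem \ref{inverse} holds for general analytic diffeomorphisms. One has to allow the symmetry $f(x)\mapsto-f^{-1}(-x)$, which preserves the staircase. The identity \eqref{identity} remains valid, but we have no logarithmic singularity at which to separate its terms. We also do not know whether the hypothesis of a simple minimum can be removed. Theorem \ref{main} needs no such hypothesis.

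Our proofs use analyticity in an essential way. For $C^\infty$ critical families, does $C^1$ equivalence of the staircases imply $C^\infty$ conjugacy of the maps with the same irrational rotation number?

\end{document}
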